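\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\K}{{\mathbb K}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\fX}{{\mathfrak X}}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Res}{Res}
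\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The threshold of the discriminant]{The log canonical threshold of the discriminant and K-stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the log canonical threshold of the dual variety of a polarized
$n$-fold tends to $1/(n+1)!$ under Veronese re-embedding, and that the next term
detects uniform K-stability. This characterizes the existence of a constant
scalar curvature K\"ahler metric, for finite automorphism group, by the
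singularities and the degree of the discriminant. The proof attaches a lattice
of sections to every divisor over the linear system, and uses a Lech-type
inequality with an entropy term. We give explicit bounds for all irreducible
representations.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth connected complex projective variety of dimension $n\ge1$,
and let $L$ be an ample line bundle. Put $V_d=H^0(X,dL)$ and $N_d=\dim V_d$. For
large $d$ the singular members of $|dL|$ form an irreducible hypersurface
$X_d^\vee\subset\P(V_d)$, the \emph{dual variety}. Its equation $\Delta$ is the
\emph{discriminant}, and we denote its degree by $\delta_d$. The pair
$(\P(V_d),cX_d^\vee)$ is Calabi--Yau for $c=N_d/\delta_d$. We compare this
number with the log canonical threshold $\lct(X_d^\vee)$. Both tend to
$1/(n+1)!$, and their ratio knows about canonical metrics on $X$ (Theorems
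\ref{numerical} and \ref{geometric}):

\smallskip
\emph{The group $\Aut(X,L)$ is finite and $c_1(L)$ contains a K\"ahler metric of
constant scalar curvature if and only if, for some $\eps>0$ and all large $d$,}
\[
\lct(X_d^\vee)\ \ge\ \Big(1+\frac{\eps}{d}\Big)\frac{N_d}{\delta_d}.
\]

The degree of a dual variety is given by the Katz--Kleiman formula \cite{GKZ},
and for irreducible representations Feh\'er, N\'emethi and Rim\'anyi \cite{FNR}
expressed it in terms of roots and weights. Much less is known about its
singularities, since the most degenerate hyperplane sections are involved.
Weyman and Zelevinsky \cite{WZ} found the components of the singular locus of
hyperdeterminants. For polynomials of degree $d$ in one variable the threshold
is $1/2+1/d$, by Opdam's work \cite{Op}. Paul \cite{Pa} expressed the K-energy
through norms of hyperdiscriminants and resultants, and Lee \cite{Le} deduced
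Chow stability from the threshold of the Chow form. Those results concern
linear degenerations, and the easy half of our theorem is in their spirit. The
other half needs \emph{all} divisors over $\P(V_d)$. The closest analogue that we
know is Berman's Gibbs stability \cite{Be,FO}, which measures the singularities
of a determinant on a high power of $X$.

Given a divisor over $\P(V_d)$, we differentiate its generic arc and obtain a
lattice in $V_d[[t]]$ whose colength is the log discrepancy. Section
\ref{sec:order} bounds the order of $\Delta$ by intersection numbers. Section
\ref{sec:colength} bounds the colength of any lattice from below by its entropy.
This settles the lattices of large entropy, and Section \ref{sec:divisor}
treats the others by means of a bounded family of degenerations of $X$. The main
theorems are proved in Section \ref{sec:main}. In Section \ref{sec:explicit} we
return to representations.

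\section{Thresholds and models}\label{sec:models}

Line bundles are written additively, and $d$ is large. The letter $C$ denotes
constants that depend on $(X,L)$ and on auxiliary parameters that have been
fixed, but never on $d$ or on the degeneration considered. $\Aut(X,L)$ is taken
modulo scalars.

\subsection{Degree and threshold}
Put $\mu=K_XL^{n-1}/L^n$. Riemann--Roch and the formula $\delta_d=c_n(J^1(dL))$
give
\begin{equation}\label{Ndelta}
\begin{split}
N_d&=\frac{L^nd^n}{n!}\Big(1-\frac{n\mu}{2d}+O(d^{-2})\Big),\\
\delta_d&=(n+1)L^nd^n\Big(1+\frac{n\mu}{(n+1)d}+O(d^{-2})\Big).
\end{split}
\end{equation}
The threshold $\lct(X_d^\vee)$ is the minimum of $\ld(E)/\ord_E\Delta$ over the
prime divisors $E$ over $\P(V_d)$, where $\ld$ is the log discrepancy. We set
\[ r_d=\lct(X_d^\vee)\,\delta_d/N_d. \]

\subsection{Models and energy}
Let $R=\C[[t]]$ and $\K=\C((t))$. A \emph{model} is a normal variety $\cX$ with
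a projective birational morphism to $X\times\P^1$ which is an isomorphism over
$t\ne0$. Divisors supported in the special fibre $\cX_0$ are \emph{vertical}.
Models are blow-ups of ideals containing a power of $t$, so we may equally
regard them as schemes over $R$. Classes on $X$ are pulled back without
notation; a product of $n+1$ of them is zero.

A \emph{model of a line bundle} $H$ is a sum $H+D$, with $D$ a vertical
$\Q$-Cartier divisor, up to pull-back to higher models. We write $\cL\le\cL'$ if
$\cL'-\cL$ is effective. \emph{Nef} means nef on the special fibre. Intersection
numbers of nef models are monotone in each factor.

A base change $t\mapsto t^r$ multiplies lengths, orders and intersection numbers
by $r$. All our inequalities are homogeneous, so we make base changes freely. In
particular we may take $\cX$ \emph{semistable}, that is, smooth with reduced
simple normal crossing special fibre. Then $A=K_{\cX/X\times\P^1}$ is effective
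and exceptional, and its coefficient along a component depends only on the
corresponding valuation. For a nef model $\vp\le L$ of $L$ put
\[
J(\vp)=\frac{-\vp^{n+1}}{(n+1)L^n},\qquad \Ent(\vp)=\frac{A\vp^n}{L^n},\qquad
\Ric(\vp)=\frac{K_X\vp^n}{L^n}+n\mu J(\vp),
\]
and $M=\Ent+\Ric$. Call $\vp$ \emph{normalized} if $L-\vp$ does not contain the
strict transform of $X\times\{0\}$. In that case $J$ and $M$ are the usual
non-Archimedean norm and Mabuchi functional \cite{BHJ,DR}. We have
$-\vp^{n+1}=\sum_{j=0}^n(L-\vp)\vp^jL^{n-j}$, a sum of non-negative terms.
Expanding in the same way, for a fixed line bundle $B$ on $X$ we get
\begin{equation}\label{mixed}
|B\vp^n|\le CJ(\vp).
\end{equation}

\begin{lemma}\label{hodge}
Let $\vp,\psi$ be nef models of $L$, and $\Theta=\psi^{n+1}-\vp^{n+1}$.

\textup{(a)} $(n+1)(\psi-\vp)\psi^n\le\Theta\le(n+1)(\psi-\vp)\vp^n$.

\textup{(b)} Suppose that $\vp\le\psi\le L$ and $J(\vp)\le s$. If $\cB$ is a nef
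model of $L$ with $L-s\cX_0\le\cB\le L$, then
$0\le\cB(\psi^n-\vp^n)\le C(\Theta+\sqrt{\Theta s})$.
\end{lemma}

\begin{proof}
Let $u=\psi-\vp$ and $T=\psi^i\vp^{n-1-i}$. By the Hodge index theorem the form
$-DD'T$ on vertical divisors is positive semidefinite. Hence the numbers
$u\psi^j\vp^{n-j}$, whose sum is $\Theta$, decrease with $j$. This is (a).

In (b) we must bound $u\cB T=u\vp T+u(\cB-\vp)T$. We have $u\vp T\le\Theta$ and
$-u^2T\le u\vp T\le\Theta$. Also $-(L-\vp)^2T\le(L-\vp)\vp T\le-\vp^{n+1}\le Cs$,
and $-(L-\cB)^2T\le(L-\cB)\cB T\le sL^n$. Apply the Cauchy--Schwarz inequality.
\end{proof}

A \emph{lattice} is a submodule $\Lambda\subset V_d\otimes R$ of finite colength
$\ell(\Lambda)$. Put $H=dL$. The lattice generates a subsheaf $\fa\otimes H$. On
a model where $\fa=\cO(-F)$ we get a nef line bundle $\cH=H-F$, and we set
$\vp_\Lambda=\cH/d$. The \emph{multiplicity} of $\Lambda$ is
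\begin{equation}\label{mult}
e(\Lambda)=-\cH^{n+1}=\sum_{j=0}^nF\cH^jH^{n-j}=(n+1)L^nd^{n+1}J(\vp_\Lambda).
\end{equation}
On the normalized blow-up of $\fa$ the bundle $\cH+H$ is relatively ample. So
every component of the special fibre has positive intersection with some
$\cH^jH^{n-j}$, and \eqref{mult} gives $F\le e(\Lambda)\cX_0$. Thus
\begin{equation}\label{depth}
t^{e(\Lambda)}\ \text{lies in the integral closure of }\fa.
\end{equation}

\subsection{K-stability}
The \emph{stability threshold} is
\[
\sigma=\inf M(\vp)/J(\vp),
\]
taken over the normalized nef models with $J(\vp)>0$. It is finite by
\eqref{mixed}. We use the following known results.

\begin{theorem}\label{known}
We have $\sigma>0$ if and only if $\Aut(X,L)$ is finite and $c_1(L)$ contains a
K\"ahler metric of constant scalar curvature. In that case $(X,dL)$ is Chow
stable for all large $d$.
\end{theorem}

Indeed, nef models are limits of ample ones, so $\sigma>0$ is uniform
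K-stability with respect to arcs. Dervan and Reboulet \cite{DR} deduce it from
the existence of the metric, using \cite{BDL}, and show that it forces
$\Aut(X,L)$ to be finite. It implies uniform K-stability for test
configurations, and then the metric exists by Trusiani \cite[Theorem A]{Tr},
building on Chen--Cheng \cite{CC}; see also \cite{BJ,DZ}. The last assertion is
due to Donaldson \cite{Do}, combined with \cite{Zh}.

\section{Calculation of the order of the discriminant}\label{sec:order}

Let $H$ be very ample and $V=H^0(X,H)$. We consider two situations. In the first
$W=J^1(H)$, $f\in V\otimes R$ gives the section $j^1f$ of $W$, and $P=\Delta$
(the dual is assumed to be a hypersurface). In the second $W=H^{\oplus(n+1)}$,
$f\in(V\otimes R)^{n+1}$ is itself a section of $W$, and $P=\Res$ is the Chow
form.

\begin{lemma}\label{chern}
Let $\cE$ be a vector bundle on a model, equal to $W$ over $t\ne0$. Suppose that
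the section given by $f$ is regular and has no zeros along the special fibre.
Then $\ord P(f)=-c_{n+1}(\cE)$.
\end{lemma}

\begin{proof}
By properness $P(f)\ne0$. In both situations the incidence variety is smooth and
maps birationally onto $\{P=0\}$, and $\deg P=c_n(W)$. Replace $f$ by a
polynomial curve of large degree $T$ which has the same high jet at $0$ and is
otherwise general. It defines a section of $\cE\otimes\cO_{\P^1}(T)$. This
section has one transversal zero over each zero of $P(f)$ in
$\P^1\setminus\{0\}$, and no other zeros. Hence
$c_{n+1}(\cE)+Tc_n(W)=T\deg P-\ord P(f)$.
\end{proof}

In particular $e(\Lambda)$ is the order of $\Res$ at $n+1$ general elements of
$\Lambda$. Write $\Lambda=g(V\otimes R)$. If the Chow form is semistable, some
homogeneous $SL(V)$-invariant does not vanish on it. Evaluating this invariant
on $g^*\Res$ gives Mumford's inequality \cite{Mu}
\begin{equation}\label{chow}
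\frac{\ell(\Lambda)}{\dim V}\ge\frac{e(\Lambda)}{(n+1)H^n},
\qquad\text{that is,}\qquad \frac{\ell(\Lambda)}{N_d}\ge dJ(\vp_\Lambda)
\ \text{ for }H=dL.
\end{equation}

Fix an integer $a\geq1$. A \emph{twisted tangent bundle of size $s$} is a vector
bundle $\cT$ on a model, equal to $T_X$ over $t\ne0$, together with a line
bundle $\cB$ which is a nef model of $aL$. We require that $\cT\otimes\cB$ is
nef and that, for some integer $0\le s_0\le s$,
\[
t^{s_0}T_X\subset\cT\subset T_X,\qquad aL-s_0\cX_0\le\cB\le aL.
\]
For large $a$ the pair $(T_X,aL)$ is an example of size $0$. Define the vertical
divisor $A_\cT$ by $c_1(\cT)=-K_X-A_\cT$, and put
\[
M_\cT(\vp)=A_\cT\vp^n/L^n+\Ric(\vp).
\]
Let $\cD$ be the bundle of first order differential operators on $dL$ with
symbol in $\cT$. It is an extension of $\cT$ by $\cO$. If $f\in V_d\otimes R$
and $\Delta(f)\ne0$, then on a higher model $\cD f$ generates a line bundle
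$\cU=\cU(\cT,f)\le dL$. By Lemma \ref{chern},
\begin{equation}\label{orddelta}
\ord\Delta(f)=-c_{n+1}(\cD^*\otimes\cU).
\end{equation}

\begin{proposition}\label{order}
Let $\cT$ have size $s$. Let $\vp$ be a nef model of $L$ with $J(\vp)\le s$ and
$d\vp\le\cU(\cT,f)$. Then
\[
\frac{\ord\Delta(f)}{\delta_d}\le dJ(\vp)-\frac{M_\cT(\vp)}{n+1}+\frac{Cs}{d},
\]
where $C$ and the required lower bound for $d$ depend only on $X$, $L$ and $a$.
\end{proposition}

\begin{proof}
Put $p=d+a$, $pU=\cU+\cB$, $p\vp'=d\vp+\cB$ and $\cE=(\cT\oplus\cO)\otimes\cB$.
The line bundle $pU$ is a quotient of the nef bundle $\cD\otimes\cB$, so it is
nef. We have $\vp'\le U\le L$ and $J(U)\le J(\vp')\le2s$. By \eqref{orddelta},
\[
-\ord\Delta(f)=\sum_{j}(-1)^jp^{n+1-j}c_j(\cE)U^{n+1-j}.
\]

We claim that $|c_j(\cE)U^{n+1-j}|\le Cs$. It suffices to treat a monomial $Q$
of degree $j$ in the Segre classes. The bundle $\cE$ lies between the nef
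bundles $t^{2s_0}W$ and $W=(T_X\oplus\cO)\otimes aL$. The number
$Q(\cE)U^{n+1-j}$ is an intersection of nef divisors on a fibre product of
projective bundles, so it is monotone in $\cE$. Hence it differs from
$Q(W)U^{n+1-j}$ by at most $Cs$. Now write $U^{n+1-j}-L^{n+1-j}$ as $U-L$ times
a sum of products of nef classes. Both $Q(W)$ and $c_1(W)^j-Q(W)$ are
non-negative combinations of Schur classes of $W$, so they are non-negative on
products of nef classes \cite[\S8.3]{La}. This bounds $|Q(W)U^{n+1-j}|$ by
$CJ(U)$ and proves the claim.

Thus $-\ord\Delta(f)=p^n\big(pU^{n+1}-c_1(\cE)U^n\big)+O(d^{n-1}s)$. Let
$\Theta=U^{n+1}-\vp'^{\,n+1}\geq 0$. After adding a fixed ample class of $X$, the
nef class $c_1(\cE)$ becomes a model of a multiple of $L$. So Lemma
\ref{hodge}(b) gives
\[
p\Theta-c_1(\cE)(U^n-\vp'^{\,n})\ge p\Theta-C(\Theta+\sqrt{\Theta s})\ge-Cs/p.
\]
We may therefore replace $U$ by $\vp'$. Expand $p\vp'=d\vp+\cB$, and use
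$c_1(\cE)=(n+1)\cB-K_X-A_\cT$. All intersection numbers of $\vp$, $\cB$ and
$c_1(\cE)$ are $O(s)$ by monotonicity. We get
\[
-\ord\Delta(f)\ge d^{n+1}\vp^{n+1}+d^n(K_X+A_\cT)\vp^n-Cd^{n-1}s.
\]
Divide by $\delta_d$ and use \eqref{Ndelta}.
\end{proof}

\section{The colength of a lattice}\label{sec:colength}

No stability is assumed in this section. The first lemma is a consequence of the
fact that multiplication of sections is asymptotically isometric; compare Finski
\cite{Fi}.

\begin{lemma}\label{growth}
Fix $q\ge1$ and $b\ge0$ with $bL$ base point free. For large $d$ every lattice
$\Lambda\subset V_d\otimes R$ satisfies
\[
\ell(\Lambda^qV_b)\le(1+C/d)\,q^{n+1}\ell(\Lambda),
\]
where the product is taken in $V_{qd+b}\otimes R$.
\end{lemma}

\begin{proof}
Choose a real analytic metric on $L$ with positive curvature $\omega$, and use
the volume form $\omega^n/n!$. Let $\Psi(x,\bar y)$ be the holomorphic extension
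of a local weight. Let $B$ be another line bundle, with real analytic weight
$\Psi_B$. In pointwise norm, the Bergman kernel of $pL+B$ is
\[
p^ne^{p\Psi+\Psi_B}\big(1+O(1/p)\big)+O(p^{-\infty})
\]
in a fixed neighbourhood of the diagonal, and $O(p^{-\infty})$ outside it
\cite{BBS,MM}. The pointwise norm of $e^{\Psi}$ is at most
$e^{-c\,\mathrm{dist}(x,y)^2}$ with $c>0$.

Give $V_d$ and $V_b$ their $L^2$ products, with kernels $P_d$ and $P_b$. Give
$B=bL$ the Fubini--Study metric $e^{\Psi_B}=P_b$, and give $V_{qd+b}$ the
resulting $L^2$ product. Let $\mathsf m:V_d^{\otimes q}\otimes V_b\to V_{qd+b}$
be the multiplication. The operator $\mathsf m\mathsf m^*$ has kernel
$P_d^qP_b$. Compare it with the Bergman kernel of $V_{qd+b}$. Schur's test gives
\[
\mathsf m\mathsf m^*=\gamma\,(1+O(1/d)),\qquad \gamma=d^{nq}/(qd)^n,
\]
in operator norm. So $\mathsf m$ is onto, and the orthogonal projection $\Pi$
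onto $(\ker\mathsf m)^\perp$ satisfies
$\Pi\le(1+C/d)\gamma^{-1}\mathsf m^*\mathsf m$. The partial trace of
$\mathsf m^*\mathsf m$ on one factor $V_d$ is the form
$v\mapsto\int|v|^2|P_d(x,x)|^{q-1}$. Hence each such partial trace of $\Pi$ is
at most $(1+C/d)q^n$.

Write $\Lambda=g(V_d\otimes R)$, where $g$ is a polynomial matrix with
$\|g(t)\|\le1$ for small $t$. Put $G=(gg^*)^{\otimes q}\otimes1$. By concavity
of the logarithm, and since $\log gg^*\le0$,
\[
\log\frac{\det(\mathsf mG\mathsf m^*)}{\det(\mathsf m\mathsf m^*)}
\ge\tr(\Pi\log G)\ge(1+C/d)\,q^{n+1}\log\det(gg^*).
\]
As $t\to0$, the left side is $\ell(\Lambda^qV_b)\log|t|^2+O(1)$, and
$\log\det(gg^*)=\ell(\Lambda)\log|t|^2+O(1)$.
\end{proof}

Iterate the case $q=2$, $b=0$. The product of the factors $1+C/(2^jd)$ is
$1+O(1/d)$. Moreover $\Lambda^p\subset H^0(\cX,p\cH)$, whose colength is
asymptotic to $p^{n+1}e(\Lambda)/(n+1)!$. We obtain a global form of Lech's
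inequality \cite{Lech}:
\begin{equation}\label{lech}
\ell(\Lambda)\ge(1-C/d)\,\frac{e(\Lambda)}{(n+1)!}.
\end{equation}
The next proposition shows that the slack in \eqref{lech} controls the entropy.

\begin{proposition}\label{entropy}
There is a constant $c_0>0$ such that, for large $d$, every lattice
$\Lambda\subset V_d\otimes R$ satisfies
\[
\ell(\Lambda)/N_d\ge dJ(\vp_\Lambda)+c_0\Ent(\vp_\Lambda)-CJ(\vp_\Lambda).
\]
\end{proposition}

\begin{proof}
Work on a semistable model on which $\cH=H-F$ is defined. Put $e=e(\Lambda)$ and
$\eta=A\cH^n$. By \eqref{Ndelta} and \eqref{mult} it suffices to prove
\begin{equation}\label{goal}
\ell(\Lambda)\ge\frac{e}{(n+1)!}+c\,\eta-\frac{Ce}{d}
\end{equation}
with $c>0$.

\emph{Step 1: a Jacobian bound.} We have
\begin{equation}\label{jac}
A\cH^jH^{n-j}\le ne\qquad(0\le j\le n).
\end{equation}
Indeed, let $E$ be a component of $\cX_0$ with $E\cH^jH^{n-j}>0$. The map to
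$X\times\P(\Lambda)$ is generically finite on $E$. So at the generic point of
$E$ the sheaf $\Omega_{\cX/R}$ is generated by $\Omega_X$ and the forms
$d(s_i/s_0)$, where $s_i\in\Lambda$ and $s_0$ generates $\cH$. These forms lie
in $s_0^{-1}\Omega_X$. Hence $A\le nF$ along $E$, and \eqref{mult} gives
\eqref{jac}. (A finer bound of this kind is the key step of \cite{Tr}.)

\emph{Step 2: adjoint lattices.} Fix $b$ such that $bL$ is base point free and
$bL-K_X$ is ample. For $q\ge0$ put $\cP_q=q\cH+bL$, and consider the lattices
\[
R_q=H^0(\cX,\cP_q)\ \subset\ \omega_q=H^0(\cX,\cP_q+A)\ \subset\ V_{qd+b}\otimes R.
\]
By Kawamata--Viehweg vanishing, $\cP_q+A$ has no higher cohomology over $R$. So
$\ell(\omega_q)$ is a difference of two Euler characteristics. By Riemann--Roch
and \eqref{mixed},
\[
\ell(\omega_q)=\frac{e\,q^{n+1}}{(n+1)!}-\frac{q^n}{n!}\,D(1/q)\qquad(q\ge1),
\]
where $D$ is a polynomial of degree at most $n$ with
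\begin{equation}\label{D0}
D(0)=\eta/2+(bL-K_X/2)\cH^n=\eta/2+O(e/d).
\end{equation}

The nef model generated by $\omega_q$ is at most $\cP_q+A$. Lemma
\ref{hodge}(a) therefore gives
$e(\omega_q)\ge-\cP_q^{n+1}-(n+1)A\cP_q^n$. Here $-\cP_q^{n+1}\ge q^{n+1}e$. For
fixed $q$ we have $A\cP_q^n=q^n\eta+O(e/d)$ by \eqref{jac}, because $bL=(b/d)H$.
Applying \eqref{lech} to $\omega_q$, we find
\begin{equation}\label{Dq}
D(1/q)\le\eta+C_q\,e/d.
\end{equation}

\emph{Step 3: the quotient.} Choose $y_0,\dots,y_n\in\Lambda$ generating $\cH$.
Their Koszul complex and the vanishing above show that $\bigoplus_q\omega_q$ is
generated over $R[y_0,\dots,y_n]$ in degrees at most $n$. The same then holds for
$N=\bigoplus_q\omega_q/R_q$, which is killed by a power of $t$.

For large $q$, the module $N_q$ is the space of sections of the $q$-th twist of
$\pi_*\cO(bL+A)/\pi_*\cO(bL)$. Here $\pi$ is the map to the normal ample model
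of $\cH$. It is an isomorphism over the generic points of the special fibre of
the target. Hence $N_q$ has length $\eta q^n/n!+O(q^{n-1})$. So the graded
$\C[y_0,\dots,y_n]$-modules $t^iN/t^{i+1}N$ have total rank $\eta$. Each of them
contains a free submodule of full rank generated in degrees at most $n$.
Therefore
\begin{equation}\label{quot}
\ell(R_q)-\ell(\omega_q)\ge\eta\binom qn\qquad(q\ge n).
\end{equation}

\emph{Step 4: the choice of $q$.} Consider the nodes $q_i=2^iq_0$, $0\le i\le n$.
By Lagrange interpolation, $\Phi(0)\le\lambda\max_i|\Phi(1/q_i)|$ for all
polynomials $\Phi$ of degree at most $n$. By scaling, $\lambda$ depends on $n$
but not on $q_0$. Fix $q_0$ so that
$n!\binom qn\ge\big(1-\frac1{4\lambda}\big)q^n$ for $q\ge q_0$.

By \eqref{Dq}, the polynomial $\Phi=\eta+Ce/d-D$ is non-negative at the nodes
when $C$ is large. By \eqref{D0} we can also arrange $\Phi(0)\ge\eta/2$. So at
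some node $q$ we have $D(1/q)\le\big(1-\frac1{2\lambda}\big)\eta+Ce/d$. With
\eqref{quot} this gives
\[
\ell(R_q)\ge\frac{e\,q^{n+1}}{(n+1)!}+\frac{q^n}{n!}\cdot\frac{\eta}{4\lambda}-\frac{Ce}{d}.
\]
Finally $\Lambda^qV_b\subset R_q$, so \eqref{goal} follows from Lemma
\ref{growth}.
\end{proof}

\section{The lattice of a divisor}\label{sec:divisor}

Let $E$ be a prime divisor on a smooth variety $Y$ with a birational morphism to
$V_d$. Choose \'etale coordinates $t,z_2,\dots,z_{N_d}$ at a general point of
$E=\{t=0\}$, and let $k$ be the algebraic closure of $\C(E)$. The coordinates
give an embedding $\cO_{Y,E}\subset k[[t]]$ with $z_i\in k$. The field $k$ is
isomorphic to $\C$ over a finitely generated field of definition of $(X,L)$. So
all the preceding statements hold over $k$, with the same constants. In this
section $R=k[[t]]$ and $\K=k((t))$.

The map $Y\to V_d$ defines a vector $f\in V_d\otimes R$ with
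$\ord\Delta(f)=\ord_E\Delta$. Extend $\partial/\partial z_i$ to $k$, and let it
act on the coefficients of Laurent series. Let $\fd$ be the $R$-module spanned
by these derivations and $t\,\partial/\partial t$. Every $\partial\in\fd$ is
\emph{logarithmic}: $\partial u/u\in R$ for all $u\in\K^\times$. We define
\[
\Lambda=\fd f\subset V_d\otimes R.
\]
Its determinant is $t$ times the Jacobian of $Y\to V_d$. Hence
\begin{equation}\label{ldE}
\ell(\Lambda)=\ld(E).
\end{equation}
Under base change we extend scalars in $\fd$ and $\Lambda$; the derivations
remain logarithmic. If $E$ is pulled back from a divisor over $\P(V_d)$, then
the Euler field belongs to $\fd$. In that case $f\in\Lambda$ and
$f\notin tV_d\otimes R$, so $\vp_\Lambda$ is normalized.

Extend each $\partial\in\fd$ to $\K(X)$ by letting it kill $\C(X)$. The
following lemma is a valuative form of the generic integral dependence used in
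Teissier's theory of equisingularity \cite{Te}.

\begin{lemma}\label{deriv}
Let $\cO$ be the local ring of a component of the special fibre of a semistable
model, and let $\partial\in\fd$. There is a $\K$-derivation $\xi$ of $\K(X)$
such that $\tilde\partial=\partial+\xi$ satisfies $\tilde\partial u/u\in\cO$ for
all $u\ne0$. Moreover $\xi\in T_X\otimes\cO$. Consequently
$d\vp_\Lambda\le\cU(T_X,f)$.
\end{lemma}

\begin{proof}
The ring $\cO$ is essentially \'etale over $R[w_1,\dots,w_n]_{(t)}$ for suitable
$w_i$. Let $\tilde\partial$ be the extension of $\partial|_\K$ that kills the
$w_i$. It preserves $\cO$, and $t$ is a uniformizer with
$\tilde\partial t/t\in R$. This proves the first assertion. For local coordinates
$x_i$ on $X$ we have $\xi x_i=\tilde\partial x_i\in\cO$, which is the second. In
a local trivialization of $dL$ on $X$,
\begin{equation}\label{df}
\partial f=\tilde\partial f-\xi f\ \in\ \cO f+\cO\,\xi f.
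\end{equation}
This holds along every component, and the last assertion follows.
\end{proof}

With $\cT=T_X$, Proposition \ref{order} sees $\Ric$ but not the entropy. The
missing term is recovered from a better $\cT$, at the price of a few
derivations.

\begin{proposition}\label{select}
Fix $\Gamma,\eps>0$. There are constants $a$ and $C$, independent of $d$ and
$E$, with the following property. Suppose that $\vp=\vp_\Lambda$ is normalized
and that $\Ent(\vp)\le\Gamma J(\vp)$. Put $s=CJ(\vp)$. Then, after a base
change, there are a twisted tangent bundle $\cT$ of size $s$ and a sublattice
$\Lambda'\subset\Lambda$ of colength at most $s$ in $\Lambda$ such that
\[
M_\cT(\vp)\ge(\sigma-\eps)J(\vp)\qquad\text{and}\qquad d\vp_{\Lambda'}\le\cU(\cT,f).
\]
\end{proposition}

\begin{proof}
Write $J=J(\vp)$. Fix a very ample $H_0$ and $b\geq1$ with $bL-K_X-nH_0$ ample.
Let $\beta$ be a large integer, to be chosen in Step 4 in terms of $\Gamma$ and
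$\eps$, and let $m=\beta^2$.

\emph{Step 1: a family of models.} Let $S_0=\End(V_{m+b})$. The image of the
universal endomorphism generates an ideal $\mathfrak A$ on $X\times S_0$, which
is trivial where the determinant is non-zero. Apply semistable reduction over
the base $S_0$ to the blow-up of $\mathfrak A$, in the form which preserves a
smooth generic fibre (\cite[Theorem 4.7]{ALT}, based on \cite{ATW}, with
Kawamata's covering trick). It provides a projective alteration $S\to S_0$ and a
projective birational morphism $\fX\to X\times S$ with these properties:
\begin{itemize}
\item $\fX$ and $S$ are smooth, and $\mathfrak A$ is invertible on $\fX$;
\item $\fX\to X\times S$ is an isomorphism over the generic point of $S$;
\item $\fX\to S$ is semistable with respect to a normal crossing divisor on $S$
and its preimage $Z$. That is, it is locally a product of a smooth map and of
maps $(x_1,\dots,x_r)\mapsto x_1\cdots x_r$.
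\end{itemize}
Let $\mathfrak T$ be the relative logarithmic tangent bundle. Choose a
polynomial $h\neq0$ on $S_0$ such that over $\{h\ne0\}$ the map $S\to S_0$ is
\'etale, $Z$ is empty and $\fX=X\times S$. Since $X\times S$ is smooth, there
are an integer $a$ and an effective exceptional divisor $E_0$ such that
$\mathfrak B=aL-E_0$ is ample over $S$ and $\mathfrak T\otimes\mathfrak B$ is
generated over $S$. For some integer $C_0$,
\begin{equation}\label{poles}
h^{C_0}T_X\subset\mathfrak T\subset T_X,\qquad E_0\le C_0\operatorname{div}h,\qquad
h^{C_0}\Omega_\fX(\log Z)\subset\Omega_{X\times S_0},
\end{equation}
with all sheaves pulled back to $\fX$. These data do not depend on $d$ or $E$.

\emph{Step 2: approximation at level $m$.} This is Demailly's approximation by
multiplier ideals. After a base change, $m\vp$ has integral coefficients along
the components $E'$ with $E'\vp^n>0$. Let $\fa$ be the ideal of $\Lambda$, and
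let $\cJ=\cJ(\fa^{m/d})$ on $X\times\mathbb A^1$. By Nadel vanishing and
Castelnuovo--Mumford regularity, $\cJ\otimes(m+b)L$ is generated by its sections
\cite[\S9.4]{La}. They form a lattice $\Lambda_m\subset V_{m+b}\otimes R$; let
$\vp_m$ be the associated model of $L$.

Subadditivity \cite[\S9.5]{La} gives $\fa^m\subset\cJ(\fa^m)\subset\cJ^d$. Hence
$(m+b)\vp_m\ge m\vp+bL$, and so $\vp\le\vp_m\le L$. By the definition of $\cJ$,
we have $(m+b)\vp_m\le m\vp+bL+A$ along the components $E'$. Therefore
\begin{equation}\label{approx}
(\vp_m-\vp)\vp^n\le\frac{b(L-\vp)\vp^n+A\vp^n}{m+b}\le\frac{C_1J}{m},
\end{equation}
where $C_1=(b(n+1)+\Gamma)L^n$ does not depend on $\beta$.

\emph{Step 3: the arc in the family.} Put $T=e(\Lambda_m)$. Then $T\le CJ$,
since $J(\vp_m)\le J$. The ideal $\cJ$ is integrally closed, so
$t^TV_{m+b}\subset\Lambda_m$ by \eqref{depth}. Let $g_1\in S_0(R)$ have image
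$\Lambda_m$. The polynomial $\kappa\mapsto h(g_1\kappa)$ takes a value of order
at most $T\deg h$ on $S_0(R)$, because $g_1\kappa$ can be $t^T$ times any
constant matrix. It therefore takes such a value at a general constant $\kappa$.
Put $g=g_1\kappa$ for this $\kappa$. Then $g$ has image $\Lambda_m$ and
$\ord h(g)\le CJ$.

After a base change, $g$ lifts to $S(R)$. Let $\cY$, $\cT$, $\cB$ be the
pull-backs of $\fX$, $\mathfrak T$, $\mathfrak B$. Then $\cY$ is a normal model
with reduced special fibre, and $\vp_m$ is defined on it. By \eqref{poles},
$(\cT,\cB)$ is a twisted tangent bundle of size $CJ$. At the generic points of
$\cY_0$ the morphism to $\operatorname{Spec}R$ is smooth and $\cT$ is its
relative tangent bundle. So $A_\cT$ and $A$ have the same coefficients along the
components of $\cY_0$.

\emph{Step 4: the first inequality.} We use the envelope which underlies the
$K^\beta$-stability of Darvas and Zhang \cite{DZ}. Let $\cX$ be a semistable
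model which dominates $\cY$ and on which $\vp$ is defined, and put
\[
\cN=\beta\vp_m+bL+A.
\]
Over $\mathbb A^1$ this is $K_\cX$ plus a semiample and big class. By
\cite[Theorem 1.2]{BCHM} it has an ample model. Its ample class defines a nef
model $(\beta+b)\psi\le\cN$ of $(\beta+b)L$. The ample model is a birational
contraction of $\cX$, and $(\beta+b)\psi=\cN$ along the components that are not
contracted. Since $\beta\vp_m+bL$ is semiample and $A$ is effective and
exceptional, we have $\beta\vp_m+bL\le(\beta+b)\psi\le(\beta+b)L$. Thus
$\vp\le\psi\le L$, and $\psi$ is normalized.

Consider the vertical divisor
\[
G=(\beta+b)\psi-\beta\vp_m-bL=\beta(\psi-\vp)-\beta(\vp_m-\vp)+b(\psi-L).
\]
The contracted components do not contribute to intersections with $\psi^n$, so
$G\psi^n=L^n\Ent(\psi)$. Along the components of $\cY_0$ we have $G\le A_\cT$.
As $\psi$ is nef, and $\vp_m$ and $A_\cT$ are defined on $\cY$, the negativity
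lemma gives $G\le A_\cT$ everywhere.

Put $\Theta=\psi^{n+1}-\vp^{n+1}$. From $(\beta+b)\psi\le\cN$ we get
\[
(\beta+b)(\psi-\vp)\le\beta(\vp_m-\vp)+b(L-\vp)+A.
\]
Intersect with $\vp^n$. Then \eqref{approx} and Lemma \ref{hodge}(a) give
$\Theta\le2(n+1)C_1J/\beta$.

Now intersect the three terms of $G$ with $\vp^n-\psi^n$. The first gives a
non-negative number by Lemma \ref{hodge}(a). The second gives at least
$-\beta(\vp_m-\vp)\vp^n\ge-C_1J/\beta$. The third gives at least $-b\Theta$,
because $(\psi-L)\vp^n\ge(\vp-L)\vp^n$ and $L\psi^n\ge L\vp^n$. Hence
\[
A_\cT\vp^n\ge G\vp^n\ge L^n\Ent(\psi)-C_1J/\beta-b\Theta.
\]
By Lemma \ref{hodge}(b) with $\cB=L$, the values of $\Ric$ and of $J$ at $\vp$
and $\psi$ differ by $O(\Theta+\sqrt{\Theta J})$. Since
$M(\psi)\ge\sigma J(\psi)$, we obtain
\[
M_\cT(\vp)\ge(\sigma-C_2/\sqrt\beta\,)J,
\]
with $C_2$ independent of $\beta$. We choose $\beta$ with $C_2/\sqrt\beta\le\eps$.

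\emph{Step 5: the second inequality.} Let $\fd'\subset\fd$ consist of the
derivations $\partial$ for which all entries of $\partial g$ are divisible by
$h(g)^{C_0}$. Its colength is at most $C_0\dim S_0\cdot\ord h(g)\le CJ$. Put
$\Lambda'=\fd'f$.

Let $\partial\in\fd'$, and apply Lemma \ref{deriv} on a semistable model
dominating $\cY$. Derivations of $\K(X)$ define linear forms on the pull-back of
$\Omega_\fX(\log Z)$. The form defined by $\tilde\partial$ takes values in
$\cO$, since $\tilde\partial$ is logarithmic. So does the form defined by
$\partial$: this derivation kills $\Omega_X$, and we have the last inclusion of
\eqref{poles}. Their difference $\xi$ kills $\K$, so it factors through the
relative logarithmic forms. Thus $\xi\in\cT\otimes\cO$. Now \eqref{df} shows
that $\partial f$ is a section of $\cU(\cT,f)$. Hence
$d\vp_{\Lambda'}\le\cU(\cT,f)$.
\end{proof}

\section{Threshold formulas for the discriminant}\label{sec:main}

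\begin{theorem}\label{numerical} {\bf Main Theorem---Numerical Version.}
For every polarized manifold $(X,L)$ of dimension $n$,
\[
\lct(X_d^\vee)=\frac1{(n+1)!}+O(1/d)\qquad\text{and}\qquad
\limsup_{d\to\infty}\,d(r_d-1)\le\frac{n+3}{2(n+1)}\,\sigma.
\]
If $(X,dL)$ is Chow semistable for all large $d$, then also
\[
\liminf_{d\to\infty}\,d(r_d-1)\ge\frac{\sigma}{n+1}.
\]
\end{theorem}

\begin{proof}
\emph{The upper bound.} Let $\vp$ be a normalized nef model with $J(\vp)>0$ on a
semistable $\cX$, and let $r\vp$ be Cartier. By vanishing and regularity there
is a model $\cB$ of some $aL$ whose sum with any nef line bundle is relatively
very ample and has no higher direct images. Twisting by a multiple of $\cX_0$, we make
$\cB/a$ normalized. Write $d=a+p+qr$ with $0\le p<r$, and put
\[
\cL_d=\cB+pL+qr\vp=d\vp_d,\qquad\Lambda=H^0(\cX,\cL_d)\subset V_d\otimes R.
\]
Then $\vp_d\to\vp$ on the fixed model $\cX$. Riemann--Roch and \eqref{Ndelta}
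give
\[
\ell(\Lambda)/N_d=dJ(\vp_d)+M(\vp_d)/2+O(1/d).
\]

Let $\cT$ be the relative logarithmic tangent bundle of $\cX$, so that
$A_\cT=A$. By Bertini's theorem, a general $f\in\Lambda$ is transversal to all
strata of $\cX_0$. Since $\cT$ surjects onto the tangent bundle of each stratum,
$\cD f$ generates $\cL_d$. So \eqref{orddelta} applies with $\cU=\cL_d$, and
\[
\ord\Delta(f)/\delta_d=dJ(\vp_d)-M(\vp_d)/(n+1)+O(1/d).
\]
Every element of $\Lambda$ has at least this order. The arcs of $\Lambda$ not
centred at the origin form a cylinder of codimension $\ell(\Lambda)$.
Musta\c t\u a's formula \cite{Ms} gives
$\lct(X_d^\vee)\le\ell(\Lambda)/\ord\Delta(f)$. Hence
\begin{equation}\label{upper}
r_d\le1+\Big(\frac12+\frac1{n+1}\Big)\frac{M(\vp)}{dJ(\vp)}+O(d^{-2}).
\end{equation}
Taking the infimum over $\vp$ gives the bound for the upper limit.

\emph{The first order term.} Let $E$ compute $\lct(X_d^\vee)$, and pull it back
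to a divisor over $V_d$. Let $f$, $\Lambda$ and $\vp=\vp_\Lambda$ be as in
Section \ref{sec:divisor}. Put
\[
x=\ell(\Lambda)/N_d,\qquad y=\ord\Delta(f)/\delta_d>0,\qquad J=J(\vp).
\]
Then $r_d=x/y$ by \eqref{ldE}. Lemma \ref{deriv} and Proposition \ref{order}
with $\cT=T_X$ give the first of the following inequalities, and Proposition
\ref{entropy} gives the second:
\begin{equation}\label{crude}
y\le(d+C)J,\qquad x\ge(d-C)J+c_0\Ent(\vp).
\end{equation}
So $r_d\ge1-C/d$. With \eqref{upper} and \eqref{Ndelta} this proves the first
assertion.

\emph{The second order term.} Assume Chow semistability. Fix $\eps>0$ and put
$\tau=\sigma/(n+1)-\eps$. We claim that for all large $d$
\begin{equation}\label{gap}
x-y\ge\tau J.
\end{equation}
Choose $\Gamma>0$ with $c_0\Gamma-2C\ge\tau$, where $C$ is as in \eqref{crude}.
If $\Ent(\vp)>\Gamma J$, then \eqref{gap} follows from \eqref{crude}.

Otherwise apply Proposition \ref{select}, enlarging $s=CJ$ so that $s\geq 2J$,
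and put $\vp'=\vp_{\Lambda'}$. The bound on the colength gives
$\vp-(s/d)\cX_0\le\vp'\le\vp$. So $J(\vp')\le s$ for large $d$. The class
$K_X+A_\cT$ is a difference of nef models of fixed line bundles, so
$M_\cT(\vp')\ge M_\cT(\vp)-CJ/d$. Now \eqref{chow} for $\Lambda'$ and
Proposition \ref{order} give
\[
x\ge dJ(\vp')-\frac{s}{N_d},\qquad
y\le dJ(\vp')-\frac{(\sigma-\eps)J}{n+1}+\frac{CJ}{d}.
\]
The constants do not depend on $d$, so \eqref{gap} holds for large $d$.

If $\tau\ge0$, then \eqref{gap} and \eqref{crude} give $r_d\ge1+\tau/(d+C)$. If
$\tau<0$, we use $J\le x/d$, which is \eqref{chow}, and get $r_d\ge1+\tau/d$.
Let $\eps\to0$.
\end{proof}

\begin{theorem}\label{geometric} {\bf Main Theorem---Geometric Version.}
The following are equivalent.
\begin{enumerate}
\item $\Aut(X,L)$ is finite and $c_1(L)$ contains a K\"ahler metric of constant
scalar curvature.
\item For some $\eps>0$, the inequality
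$\lct(X_d^\vee)\ge(1+\eps/d)N_d/\delta_d$ holds for all large $d$.
\item For some $\eps>0$, this inequality holds for infinitely many $d$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1). By Theorem \ref{known}, $\sigma>0$ and $(X,dL)$ is Chow stable for
large $d$. So Theorem \ref{numerical} gives (2), with any $\eps<\sigma/(n+1)$.
Clearly (2) implies (3). If (3) holds, the upper bound of Theorem
\ref{numerical} forces $\sigma>0$, and Theorem \ref{known} gives (1).
\end{proof}

\begin{corollary}\label{klt}
Under condition \textup{(1)}, for all large $d$ the Calabi--Yau pair
\[
\big(\P(V_d),\ (N_d/\delta_d)X_d^\vee\big)
\]
is Kawamata log terminal, and the log canonical threshold of the polynomial
$\Delta$ on $V_d$ is exactly $N_d/\delta_d$. Conversely, if this pair is log
canonical for infinitely many $d$, then $(X,L)$ is K-semistable.
\end{corollary}

\begin{proof}
Blowing up the origin shows that the threshold on $V_d$ is the minimum of
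$N_d/\delta_d$ and $\lct(X_d^\vee)$. In the converse, Theorem \ref{numerical}
gives $\sigma\ge0$.
\end{proof}

\begin{remark}
The two bounds of Theorem \ref{numerical} differ by the factor $(n+3)/2$. The
loss occurs in \eqref{chow}, where we use only the sign of the Chow weight. We
do not prove that $d(r_d-1)$ converges when $\sigma\neq0$.
\end{remark}

\section{Some more explicit cases}\label{sec:explicit}

Let $V$ be the irreducible representation of a reductive group with highest
weight $\lambda$. Realize it as $H^0(X,L)$, where $X$ is the corresponding flag
variety, of dimension $n\geq1$. Suppose that the discriminant
$D_\lambda\subset V$ is a hypersurface. Here no re-embedding is needed. Let
$\rho$ be half the sum of the positive roots.

\begin{theorem}\label{reps}
We have
\[
\frac1{(n+1)!}\prod_{\alpha}\Big(1+\frac{\langle\rho,\alpha^\vee\rangle}{\langle\lambda,\alpha^\vee\rangle}\Big)
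\ \le\ \lct(V,D_\lambda)\ \le\ \frac{\dim V}{\deg D_\lambda},
\]
where $\alpha$ runs over the positive roots with
$\langle\lambda,\alpha^\vee\rangle>0$. In particular the threshold always
exceeds $1/(n+1)!$. For the multiples $d\lambda$ we have $r_d=1+o(1/d)$.
\end{theorem}

The degree on the right is given by the formula of \cite{FNR}.

\begin{proof}
The upper bound comes from the blow-up of the origin. Let $E$ be any divisor
over $V$, with $f$ and $\Lambda$ as in Section \ref{sec:divisor}. The first
order operators on $L$ are generated by the Lie algebra and the scalars. So the
line bundle $\cU=\cU(T_X,f)$ is generated by $D_0f,\dots,D_nf$, for general
global operators $D_i$. The polynomial $v\mapsto\Res(D_0v,\dots,D_nv)$ vanishes
on $D_\lambda$, so it is divisible by $\Delta$. By Lemmas \ref{chern} and
\ref{deriv},
\[
\ord_E\Delta\le\ord\Res(D_0f,\dots,D_nf)=-\cU^{n+1}\le e(\Lambda).
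\]
The Chow form of $X$ is semistable by Kempf's theorem \cite{Ke}. So \eqref{chow}
and \eqref{ldE} give
\[
\frac{\ld(E)}{\ord_E\Delta}\ge\frac{\dim V}{(n+1)L^n}.
\]
Now use Weyl's dimension formula and its consequence
$L^n=n!\prod_\alpha\langle\lambda,\alpha^\vee\rangle/\langle\rho,\alpha^\vee\rangle$.

Both bounds of Theorem \ref{numerical} apply to $X$, and together they force
$\sigma\ge0$. Since $\Aut(X,L)$ is infinite, $\sigma=0$. This gives the last
assertion.
\end{proof}

\begin{example} {\bf The classical discriminant.}
For forms of degree $d\ge2$ in $n+1$ variables, Boole's formula
$\delta_d=(n+1)(d-1)^n$ gives
\[
\frac{\binom{n+d}{n}}{(n+1)\,d^n}\le\lct(\Delta)\le\frac{\binom{n+d}{n}}{(n+1)(d-1)^n}.
\]
For $n=1$ the bounds are $1/2+1/(2d)$ and $1/2+1/(d-1)$, and the known value
$1/2+1/d$ lies between them.
\end{example}

\begin{example} {\bf Isolated hypersurface singularities.}
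The polynomials of degree at most $d$ give a versal deformation of any isolated
hypersurface singularity in $n$ variables, once $d$ is large. The pull-back of
the local discriminant is then part of a germ of the classical one. Hence the
discriminant of the semiuniversal deformation has log canonical threshold
greater than $1/(n+1)!$, however large the Milnor number is.
\end{example}

\begin{example} {\bf Calabi--Yau and canonically polarized manifolds.}
Suppose that $K_X$ is numerically trivial and $L$ is arbitrary, or that
$L=K_X$. Then condition (1) of Theorem \ref{geometric} holds by the theorems of
Aubin and Yau. By Corollary \ref{klt}, for large $d$ the threshold of the
discriminant is a quotient of characteristic numbers:
\[
\lct(\Delta)=\chi(X,dL)\big/c_n\big(J^1(dL)\big).
\]
\end{example}

\begin{thebibliography}{BCHM}

\bibitem[ALT]{ALT} K. Adiprasito, G. Liu, M. Temkin, \emph{Semistable reduction in characteristic 0}, arXiv:1810.03131.

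\bibitem[ATW]{ATW} D. Abramovich, M. Temkin, J. W{\l}odarczyk, \emph{Relative desingularization and principalization of ideals}, arXiv:2003.03659.

\bibitem[Be]{Be} R. Berman, \emph{K\"ahler--Einstein metrics, canonical random point processes and birational geometry}, Algebraic Geometry: Salt Lake City 2015, Proc. Sympos. Pure Math. 97.1 (2018).

\bibitem[BBS]{BBS} R. Berman, B. Berndtsson, J. Sj\"ostrand, \emph{A direct approach to Bergman kernel asymptotics for positive line bundles}, Ark. Mat. 46 (2008).

\bibitem[BDL]{BDL} R. Berman, T. Darvas, C. Lu, \emph{Regularity of weak minimizers of the K-energy and applications to properness and K-stability}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[BHJ]{BHJ} S. Boucksom, T. Hisamoto, M. Jonsson, \emph{Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs}, Ann. Inst. Fourier 67 (2017).

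\bibitem[BJ]{BJ} S. Boucksom, M. Jonsson, \emph{On the Yau--Tian--Donaldson conjecture for weighted cscK metrics}, arXiv:2509.15016.

\bibitem[CC]{CC} X. Chen, J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics I, II}, J. Amer. Math. Soc. 34 (2021).

\bibitem[DZ]{DZ} T. Darvas, K. Zhang, \emph{A YTD correspondence for constant scalar curvature metrics}, arXiv:2509.15173.

\bibitem[DR]{DR} R. Dervan, R. Reboulet, \emph{Arcs, stability of pairs and the Mabuchi functional}, arXiv:2409.13617.

\bibitem[Do]{Do} S. Donaldson, \emph{Scalar curvature and projective embeddings, I}, J. Differential Geom. 59 (2001).

\bibitem[FNR]{FNR} L. M. Feh\'er, A. N\'emethi, R. Rim\'anyi, \emph{The degree of the discriminant of irreducible representations}, J. Algebraic Geom. 17 (2008).

\bibitem[Fi]{Fi} S. Finski, \emph{On the metric structure of section ring}, preprint, 2022.

\bibitem[FO]{FO} K. Fujita, Y. Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. 70 (2018).

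\bibitem[GKZ]{GKZ} I. Gelfand, M. Kapranov, A. Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.

\bibitem[Ke]{Ke} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).

\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[Lc]{Lech} C. Lech, \emph{Note on multiplicities of ideals}, Ark. Mat. 4 (1960).

\bibitem[Le]{Le} Y. Lee, \emph{Chow stability criterion in terms of log canonical threshold}, J. Korean Math. Soc. 45 (2008).

\bibitem[MM]{MM} X. Ma, G. Marinescu, \emph{Holomorphic Morse inequalities and Bergman kernels}, Birkh\"auser, 2007.

\bibitem[Mu]{Mu} D. Mumford, \emph{Stability of projective varieties}, Enseign. Math. 23 (1977).

\bibitem[Ms]{Ms} M. Musta\c t\u a, \emph{Singularities of pairs via jet schemes}, J. Amer. Math. Soc. 15 (2002).

\bibitem[Op]{Op} E. Opdam, \emph{Some applications of hypergeometric shift operators}, Invent. Math. 98 (1989).

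\bibitem[Pa]{Pa} S. Paul, \emph{Hyperdiscriminant polytopes, Chow polytopes, and Mabuchi energy asymptotics}, Ann. of Math. 175 (2012).

\bibitem[Te]{Te} B. Teissier, \emph{Cycles \'evanescents, sections planes et conditions de Whitney}, Ast\'erisque 7--8 (1973).

\bibitem[Tr]{Tr} A. Trusiani, \emph{A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations}, with an appendix by S. Boucksom, arXiv:2605.30063.

\bibitem[WZ]{WZ} J. Weyman, A. Zelevinsky, \emph{Singularities of hyperdeterminants}, Ann. Inst. Fourier 46 (1996).

\bibitem[Zh]{Zh} S. Zhang, \emph{Heights and reductions of semi-stable varieties}, Compositio Math. 104 (1996).

\end{thebibliography}

\end{document}
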